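\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.75cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
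\DeclareMathOperator{\mult}{mult}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\sK}{\mathsf{K}}

\title{Character Varieties and Instantons on\\ Quantum del Pezzo Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove a multiplicative version of the ADHM correspondence. It identifies local systems on a punctured sphere with instanton sheaves on the quantum del Pezzo surfaces defined by generalised double affine Hecke algebras of rank one. The same construction realises every $\GL_n$-character variety of irreducible local systems in genus zero or one as a moduli space of stable instantons. As an application, we classify the torsion-free modules of rank one over these algebras. In particular, the Calogero--Moser spaces of type $C^\vee C_n$ are Hilbert schemes of a quantum cubic surface, and they parametrise the stably free ideals of the spherical DAHA of type $C^\vee C_1$.
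\end{abstract}

\section{Introduction}\label{sec: intro}

The ADHM construction \cite{ADHM,Don} describes framed vector bundles on the projective plane in terms of matrices. Its extension to ALE spaces by P. Kronheimer and H. Nakajima \cite{KrN} gave rise to quiver varieties. It was later understood that deforming the matrix equations amounts to making the surface non-commutative \cite{KKO,BGK}. Quiver varieties of affine type are thus moduli spaces of sheaves on possibly non-commutative surfaces. The best-known example is the Calogero--Moser space $CM_n$ of conjugacy classes of pairs of $n\times n$ matrices for which $[A,B]-1$ has rank one.

\begin{theorem}[\cite{BW00,BW02}]\label{thm: BW}
Isomorphism classes of non-zero right ideals of the first Weyl algebra are in bijection with the points of $\bigsqcup_{n\ge0}CM_n$.
\end{theorem}

The space $CM_n$ is also the spectrum of the spherical Cherednik algebra of the symmetric group at the classical level \cite{EG}. One variety therefore parametrises both the ideals of a quantum algebra of rank one and the irreducible representations of a classical algebra of rank $n$.

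In the multiplicative theory, Cherednik algebras are replaced by double affine Hecke algebras (DAHAs), and quiver varieties by character varieties \cite{Ob,EGO,CBS}. The result in rank $n$ has the following analogue, due to O. Chalykh and B. Ryan. Here $\cM_n$ is a $\GL_{2n}$-character variety of the four-punctured sphere, whose definition is recalled in \S\ref{subsec: CM}.

\begin{theorem}[\cite{CR}]\label{thm: CR}
For $q=1$ and generic values of the other parameters, the spectrum of the spherical DAHA of type $C^\vee C_n$ is isomorphic to $\cM_n$.
\end{theorem}

Chalykh and Ryan suggest that this holds because both sides are deformations of a Hilbert scheme, and they propose to relate $\cM_n$ to ideals of the spherical DAHA of rank one. Behind this lies a more general question: what is the multiplicative form of the ADHM construction itself? On which surfaces, and with which condition at infinity, are character varieties moduli spaces of sheaves?

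Our main result answers this question. Let $(d_1,\dots,d_m)$ be any ordering of one of
\[
(2,2,2,2),\qquad(3,3,3),\qquad(2,4,4),\qquad(2,3,6).
\]
These are the types $\widetilde D_4,\widetilde E_6,\widetilde E_7,\widetilde E_8$, for which we put $\delta=4,3,2,1$, respectively. Let $\ell=\max d_k$. Choose monic polynomials $f_k$ of degree $d_k$, each with distinct non-zero roots. The generalised DAHA (GDAHA) of P. Etingof, A. Oblomkov and E. Rains \cite{EOR} is
\begin{equation}\label{eq: GDAHA}
\cH=\C\langle U_1,\dots,U_m\rangle\big/\big(U_1\cdots U_m-1,\ f_1(U_1),\dots,f_m(U_m)\big).
\end{equation}
It quantises an affine del Pezzo surface. We attach to it a non-commutative projective surface $X$, with a curve $D$ at infinity. A vector space $W$ with an invertible operator determines a sheaf $\cF(W)$ on $D$, which plays the role of the flat bundle with that monodromy. An \emph{instanton} is a coherent sheaf on $X$ which has no torsion along $D$, restricts to some $\cF(W)$, and has no global sections (see Definition \ref{def: instanton}).

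On the other side, consider a finite-dimensional space $V$ with operators satisfying
\begin{equation}\label{eq: matrices}
A_1\cdots A_m=1,\qquad f_1(A_1)=\dots=f_{m-1}(A_{m-1})=0.
\end{equation}
The conjugacy class of $A_m$ is unrestricted. A \emph{cyclic datum} consists of such a $V$ and an $A_m$-stable subspace $W$ which contains the image of $f_m(A_m)$ and generates $V$.

\begin{theorem}\label{thm: main}
There is an equivalence $(V,W)\mapsto E(V,W)$ from the category of cyclic data to the category of instantons on $X$, and it is valid in families. We have
\[
E(V,W)|_D\cong\cF(W),\qquad \rk E(V,W)=\frac{\ell}{d_m}\dim W.
\]
The instanton $E(V,W)$ is stable and locally free if and only if $V$ is irreducible and $W$ is the image of $f_m(A_m)$.
\end{theorem}

Fixing the conjugacy classes of the $A_k$ amounts to fixing the class of the instanton in $K_0(X)$ and its restriction to $D$. Hence the character varieties defined by \eqref{eq: matrices} are moduli spaces of instantons (Theorem \ref{thm: moduli}). We prove this for a slightly larger family of algebras, which allows any number of punctures. As a result, \emph{every $\GL_n$-character variety of irreducible local systems on a punctured sphere or torus, with arbitrary conjugacy classes, is a moduli space of stable instantons} (Corollary \ref{cor: all}).

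At the classical level, Theorem \ref{thm: main} is a statement about ordinary vector bundles. Put
\begin{equation}\label{eq: q}
\mathbf q=\prod_{k=1}^m\ \prod_{f_k(\lambda)=0}\lambda^{\ell/d_k}.
\end{equation}

\begin{theorem}\label{thm: classical intro}
Let $d_m=\ell$, let $\mathbf q=1$, and let the roots be otherwise generic. Then $X$ is a smooth del Pezzo surface of degree $\delta$. The curve $D$ is anticanonical; it is a nodal rational curve for $m=3$ and a pair of conics for $m=4$. With the exception of $\ell$ line bundles, the stable vector bundles on $X$ that are trivial on the normalisation of $D$ correspond bijectively to the irreducible solutions of \eqref{eq: matrices} with $f_m(A_m)\ne0$, up to conjugation.
\end{theorem}

Our main application is to ideals. We classify the torsion-free $\cH$-modules of rank one in all four types and for all $f_k$ as above (Theorem \ref{thm: rank one}). In type $\widetilde D_4$ this gives the following counterpart of Theorem \ref{thm: BW}.

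\begin{theorem}\label{thm: ideals intro}
Let $k_0,k_1,u_0,u_1,t$ be multiplicatively independent. Let $\cH$ be the DAHA of type $C^\vee C_1$ with $q^{1/2}=t^{-1}$ and parameters $(k_0,k_1t^{-1},u_0,u_1)$. Then the character variety $\cM_n$ with parameters $(k_0,k_1,t,u_0,u_1)$ is isomorphic to the Hilbert scheme $\Hilb^n(X\setminus D)$. Moreover, isomorphism classes of non-zero stably free right ideals of the spherical subalgebra of $\cH$ are in bijection with the points of $\bigsqcup_{n\ge0}\cM_n$.
\end{theorem}

Together with Theorem \ref{thm: CR}, this says that the spherical DAHA of rank $n$ at $q=1$ is the ring of functions on the Hilbert scheme of the DAHA of rank one at $q=t^{-2}$.

Like the proofs in the additive case \cite{LB,BW02,KKO,BGK}, ours uses a Beilinson equivalence and a monad. The difference is that $D$ is anticanonical, so the restriction of a sheaf to $D$ cannot be trivialised; it carries the monodromy at the last puncture. The main new ingredient is the compactification. Its homogeneous coordinate ring is obtained by multiplying the subalgebras $\C[U_k]\subset\cH$ in cyclic order, and it turns out to be a Hecke deformation of a dimer algebra. We control it using the Coxeter basis of Etingof and Rains \cite{ER}. No Basic Representation is needed, so the exceptional types are covered as well.

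Several earlier results are close to ours. Ideals of the quantum torus were classified by Yu. Berest, A. Ramadoss and X. Tang \cite{BRT}, along the lines of \cite{BCE}. Hilbert schemes of non-commutative planes were constructed in \cite{DNVdB,NS}, and moduli of sheaves on general non-commutative rational surfaces in \cite{Rai19}. When $\cH$ is a group algebra, our construction is toric and is closely related to the coherent-constructible correspondence \cite{FLTZ,Kuw}. Theorem \ref{thm: main} may also be seen as an algebraic, Betti analogue of the Nahm transform for doubly periodic instantons \cite{Jar,Moc}, and of Groechenig's description of Hilbert schemes by Higgs bundles \cite{Gro}. We do not compare symplectic forms, and we do not treat genus greater than one.

\subsection*{Structure of the Paper}

Section \ref{sec: surface} constructs the surface $X$ and establishes its homological properties. Section \ref{sec: data} introduces the matrix data and the boundary conditions. Theorem \ref{thm: main} and its consequences for character varieties are proved in Section \ref{sec: correspondence}. Section \ref{sec: ideals} treats modules of rank one and Calogero--Moser spaces, and Section \ref{sec: classical} treats the classical level.

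\section{The GDAHA and Its Surface}\label{sec: surface}

Modules are right modules unless stated otherwise. Subscripts on $d_k$, $U_k$, $f_k$, and on the objects $s_k$, $\Delta_k$, $S_k$ defined below, are read modulo $m$.

\subsection{The Algebra}\label{subsec: algebra}

Let $\widehat\Delta$ be the affine Weyl group generated by the reflections $s_1,\dots,s_m$ in the sides of a Euclidean $m$-gon with angles $\pi/d_k$. Its even subgroup $\Delta$ is generated by the rotations $U_k=s_ks_{k+1}$, and it is the quotient of
\[
\Gamma=\langle U_1,\dots,U_m: U_1\cdots U_m=1\rangle
\]
by the relations $U_k^{d_k}=1$. Write $\Delta_k=\langle U_k\rangle\subset\Delta$.

Fix a subgroup $\Delta'\subseteq\Delta$ of finite index, and put $\Theta=\Delta'\backslash\Delta$. Let $K=\bigoplus_{\tau\in\Theta}\C1_\tau$ be the algebra of functions on $\Theta$, and form $K\rtimes\Gamma$, in which $1_\tau g=g1_{\tau g}$. The surface $\Sigma=\mathbb R^2/\Delta'$ is a sphere or a torus. It is tiled by $m$-gons, and its \emph{vertices of colour $k$} are the orbits $v$ of $U_k$ on $\Theta$. Finite-dimensional $K\rtimes\Gamma$-modules are the same as local systems on the complement of the vertices in $\Sigma$. The monodromy around $v$ is $y_v=\sum_{\tau\in v}1_\tau U_k^{|v|}$, and
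\[
\tS_k:=K\rtimes\langle U_k\rangle\cong\prod_{v\text{ of colour }k}\Mat_{|v|}(\C[y_v^{\pm1}]).
\]
For each $v$ of colour $k$, choose a monic polynomial $f_v$ of degree $d_k/|v|$ with distinct non-zero roots. Let $f_k$ be the central element of $\tS_k$ with components $f_v(y_v)$.

\begin{definition}\label{def: H}
We put $S_k=\tS_k/(f_k)$ and
\[
\cH=(K\rtimes\Gamma)/(f_1,\dots,f_m),\qquad \cH^\circ=(K\rtimes\Gamma)/(f_1,\dots,f_{m-1}).
\]
\end{definition}

For $\Delta'=\Delta$ we have $K=\C$, and $\cH$ is the GDAHA \eqref{eq: GDAHA}. The reader may keep to this case; the general one is needed only for Corollary \ref{cor: all}. \emph{Unadorned tensor products are taken over $K$.}

The algebra $S_k$ is semi-simple, with $K$-basis $1,U_k,\dots,U_k^{d_k-1}$. Write $f_k=\sum_i\kappa_iU_k^i$ with $\kappa_i\in K$, and put
\[
\Omega_k=\sum_{c=0}^{d_k-1}U_k^c\otimes\sigma_c\in S_k\otimes S_k,\qquad \sigma_c=\sum_{i>c}\kappa_iU_k^{i-c}.
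\]
The $\sigma_c$ form another $K$-basis. Telescoping sums show that $\Omega_k$ commutes with $S_k$ and is fixed by $s\otimes s'\mapsto sU_k^{-1}\otimes U_ks'$. For every $S_k$-module $Y$ we get an exact sequence
\begin{equation}\label{eq: periodic}
0\to Y\xrightarrow{\ \Omega_k\ }Y\otimes S_k\xrightarrow{\ \phi\ }Y\otimes S_k\to Y\to0,\qquad \phi(y\otimes s)=y\otimes s-yU_k^{-1}\otimes U_ks.
\end{equation}
Indeed, $\phi$ computes $\Tor^{\tS_k}_*(Y,S_k)$, which equals $Y$ in degrees $0$ and $1$.

\subsection{The PBW Property}

The group $\Gamma$ is the even subgroup of the free product of the groups $\langle s_k\rangle$ of order two. A word of even length in the $s_k$ therefore defines an element of $\cH$. Its image in $\Delta$ will be called its \emph{value}. For each $w\in\Delta$ choose a reduced word, and let $T_w\in\cH$ be the corresponding element. The next lemma and its proof are adapted from \cite{ER}.

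\begin{lemma}\label{lem: PBW}
The $T_w$ form a basis of $\cH$ as a left $K$-module. Any even word is a combination of those $T_w$ for which $w$ is the value of a subword. A reduced word for $w$ equals $T_w$ times a unit of $K$, plus terms of smaller length.
\end{lemma}

\begin{proof}
Let $\mathbf p,\mathbf p'$ be words. Let $\mathbf w$ run through the $d_k+1$ alternating words in $s_k,s_{k+1}$ whose length is at most $d_k$ and congruent to $d_k$ modulo two. If the words $\mathbf{pwp'}$ are even, then $f_k=0$ gives a $K$-linear relation among them in which the two longest have invertible coefficients. So a braid move changes an even word by a unit of $K$ and by a combination of shorter subwords. It does not change the set of values of subwords. By Tits' theorem, braid moves turn any word into the chosen reduced word or into a word with two equal adjacent letters. Induction on length proves everything except linear independence.

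For that, regard the roots of the $f_v$ as invertible variables. The algebra $\cH$ is a matrix algebra over the quotient of the group algebra of $\pi_1(\Sigma\setminus\{\text{vertices}\})$ by the relations $f_v(y_v)=0$. If $\Sigma$ is a torus, this quotient is a quantum torus. If $\Sigma$ is a sphere, it has the form \eqref{eq: GDAHA} once the scalars $y_v$ with $\deg f_v=1$ are absorbed into one generator. In both cases it is free over the ring of parameters; for \eqref{eq: GDAHA} this is proved in \cite{EOR,ER}. The elements $1_\tau T_w$ span this free module, and they are independent at the point where $\cH=K\rtimes\Delta$. Hence they form a basis, and remain one under any specialisation.
\end{proof}

\begin{notation}
For integers $i\le j$, put
\[
R_{ij}=S_iS_{i+1}\cdots S_j\subset\cH,\qquad I_{ij}=\Delta_i\Delta_{i+1}\cdots\Delta_j\subset\Delta.
\]
For $i>j$, put $R_{ij}=0$ and $I_{ij}=\emptyset$.
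\end{notation}

\begin{lemma}\label{lem: basis}
For any choice of reduced words, $\{T_w:w\in I_{ij}\}$ is a $K$-basis of $R_{ij}$. The set $I_{ij}$ is closed downwards in $\Delta$ for the Bruhat order.
\end{lemma}

\begin{proof}
Consider the even words $\mathbf w_i\cdots\mathbf w_j$ in which $\mathbf w_k$ is a word in $s_k,s_{k+1}$. Inserting squares $s_{k+1}^2$ makes every $\mathbf w_k$ even. So these words span $R_{ij}$ over $K$, and their values form $I_{ij}$. This set of words is closed under taking even subwords; in particular, it contains a reduced word for each $w\in I_{ij}$. Both claims now follow from Lemma \ref{lem: PBW} and induction on length.
\end{proof}

\subsection{The Homogeneous Coordinate Ring}

The spaces $R_{ij}$ form a $\Z$-algebra $R$, with the products $R_{ij}\times R_{jk}\to R_{ik}$ taken in $\cH$. A \emph{graded module} is a space $N=\bigoplus_jN_j$ with an associative unital action $N_i\times R_{ij}\to N_j$. The modules $P_i=\bigoplus_jR_{ij}$ are projective. Each $P_i$ is also a left $S_i$-module, and $P_{i+1}\subset P_i$.

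We write $a$ for the element $1\in R_{j,j+1}$, for any $j$. We put $z=a^m$ and
\[
b_j=U_{j-m+1}\,a\,U_{j-m+2}\cdots a\,U_{j-1}\in R_{j-m+1,j-1}.
\]
As an element of $\cH$, $b_j$ equals $U_j^{-1}$. For a graded module $N$, the formulae in \eqref{eq: periodic} define a complex of $S_j$-modules
\[
\sK_j(N):\quad 0\to N_{j-m}\xrightarrow{\ \Omega_j\ }N_{j-m+1}\otimes S_j\xrightarrow{\ \phi\ }N_{j-1}\otimes S_j\to N_j\to0,
\]
where now $\phi(y\otimes s)=ya^{m-2}\otimes s-yb_j\otimes U_js$.

\begin{proposition}\label{prop: Koszul}
The complex $\sK_j(P_i)$ is exact for $j\ne i$, and each $P_i$ is noetherian.
\end{proposition}

\begin{proof}
\emph{The undeformed case.} Let $\cH=\C\Delta$. Orient the edges of the tiling of the plane from colour $k$ to colour $k+1$. The vertices of colour $k$ are the cosets $g\Delta_k$, and the arrows are $g\Delta_k\to g\Delta_{k+1}$ for $g\in\Delta$. Thus $g\in I_{ij}$ if and only if there is a path of length $j-i$ from $\Delta_i$ to $g\Delta_j$.

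Dividing by the translation lattice $\Lambda\subset\Delta$ gives a dimer model on a torus. A \emph{consistent $R$-charge} is a positive weight $\rho$ on the arrows such that $\rho$ sums to $2$ around every face and $1-\rho$ sums to $2$ over the arrows at every vertex. Our model has one: for $m=4$ take $\rho=1/2$, and for $m=3$ take $\rho=2/d_k$ on the arrows opposite to colour $k$. By \cite{Boc}, the Jacobi algebra of such a model has the cancellation property and is a non-commutative crepant resolution of its centre, so it is noetherian. By \cite{Dav}, its standard Calabi--Yau complex is exact.

Cancellation implies that two paths in the plane with the same ends and the same length are equal in the Jacobi algebra. The complex $\sK_j(P_i)$ is graded by $\Delta$. Its $g$-component is the part of the standard resolution of the simple module at $g\Delta_j$ spanned by paths of length $j-i$ from $\Delta_i$. It is therefore exact for $j\ne i$.

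\emph{Exactness in general.} The first map of $\sK_j(P_i)$ is injective and the last is surjective. By Lemma \ref{lem: basis} and the undeformed case, the Euler characteristic is zero. It remains to check exactness at the second term. By \eqref{eq: periodic} for $Y=\cH$, the kernel of $\phi$ is $Y'\Omega_j$, where $Y'$ is the largest right $S_j$-submodule of $\cH$ contained in $R_{i,j-m+1}$.

Choose the reduced words so that each begins with a fixed reduced word for the shortest element of its coset modulo $\langle s_j,s_{j+1}\rangle$. The $T_w$ with $w$ in one coset $g\Delta_j$ then have the form $T,TU_j,\dots,TU_j^{d_j-1}$, and they span a free right $S_j$-module. By Lemma \ref{lem: basis}, those with $w\in I_{i,j-m+1}$ are consecutive in this list. The $K$-span of fewer than $d_j$ consecutive powers of $U_j$ contains no non-zero right $S_j$-submodule. Hence $Y'$ is spanned by the $T_w$ with $w\Delta_j\subseteq I_{i,j-m+1}$. By the undeformed case these are the $w\in I_{i,j-m}$, so $Y'=R_{i,j-m}$.

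\emph{Noetherianity in general.} Write elements of $\Delta$ as $ut$, with $t\in\Lambda$ and $u$ in a fixed transversal. Order them by length $l$, then by $u$, and then by $t$ lexicographically. On pairs $(j,w)$ with $w\in I_{ij}$, define
\[
(j,w)\preceq(j',wt)\quad\text{if}\quad t\in\Lambda\cap I_{jj'}\ \text{ and }\ l(wt)=l(w)+l(t).
\]
In this situation, if $y\in1_\tau R_{ij}$ has leading term $T_w$, then $yT_t$ has leading term $T_{wt}$ by Lemma \ref{lem: PBW}. So the degrees and leading terms of a submodule of $1_\tau P_i$ form an upper set for $\preceq$. It suffices to show that every infinite sequence $(j_n,w_n)$ contains an increasing pair.

Pass to a subsequence on which $u$ is constant. The undeformed algebra is noetherian, so by Ramsey's theorem we may also assume that $w_{n'}\in w_nI_{j_nj_{n'}}$ for all $n<n'$. Finally, the set of walls separating $w$ from $1$ is described by finitely many non-negative integers, two for each class of parallel walls. By Dickson's lemma, the set for some $w_n$ is contained in the set for a later $w_{n'}$. This is the required condition on lengths.
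\end{proof}

The opposite of $\cH$ is an algebra of the same kind, with the colours reversed. So Proposition \ref{prop: Koszul} also holds for left modules. It follows that every $S_i$-module $Y$, placed in degree $i$, has the projective resolution
\begin{equation}\label{eq: resolution}
0\to Y\otimes_{S_i}P_{i+m}\to Y\otimes P_{i+m-1}\xrightarrow{\ \phi'\ }Y\otimes P_{i+1}\to Y\otimes_{S_i}P_i\to Y\to0,
\end{equation}
where $\phi'(y\otimes h)=y\otimes h-yU_i\otimes U_i^{-1}h$. For $Y=S_i$, applying $\Hom(-,N)$ to this resolution gives $\sK_{i+m}(N)$. Here $\Hom_K(S_i,N_k)$ is identified with $N_k\otimes S_i$ by $\theta\mapsto(\theta\otimes1)\Omega_i$.

\subsection{Coherent Sheaves}\label{subsec: sheaves}

\begin{definition}
The category $\coh X$ of \emph{sheaves on $X$} is the quotient of the category of finitely generated graded modules by the finite-dimensional ones. We write $\cP_i$ for the image of $P_i$, and $H^p_j(E)=\Ext^p(\cP_j,E)$.
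\end{definition}

By the preceding subsection, the graded algebra $\bigoplus_{n\ge0}\bigoplus_{k=1}^mR_{k,k+n}$ is noetherian. It is Artin--Schelter regular over its semi-simple part of degree zero, of dimension three and Gorenstein parameter $m$. The general theory of such algebras, see \cite[\S\S7--8]{AZ} and \cite[\S4]{MM}, gives the following.

\begin{proposition}\label{prop: standard}
Let $E$ be a sheaf represented by a graded module $N$.
\begin{enumerate}
\item The space $H^p_j(E)$ is finite-dimensional, and zero for $p>2$. For $j\gg0$, it equals $N_j$ if $p=0$ and vanishes otherwise.
\item We have $H^0_j(\cP_i)=R_{ij}$ and $H^1_j(\cP_i)=0$.
\item There is an autoequivalence $\omega$ of $\coh X$ with $\Ext^p(E',E)\cong\Ext^{2-p}(E,\omega E')^*$ and $\omega\cP_j\cong\cP_{j+m}$. In particular, $H^2_j(E)\cong\Hom(E,\cP_{j+m})^*$.
\item Let $\cP=\cP_1\oplus\dots\oplus\cP_m$ and $\cB=\bigoplus_{1\le i\le j\le m}R_{ij}$. Then $\RHom(\cP,-)$ is an equivalence from $D^b(\coh X)$ to the bounded derived category of finite-dimensional $\cB$-modules.
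\end{enumerate}
\end{proposition}

The resolution \eqref{eq: resolution} is an exact complex of sheaves. It yields a spectral sequence with rows $\sK_j(H^p_\bullet(E))$ which converges to zero. Consequently, for $p=1,2$,
\begin{equation}\label{eq: onto}
H^p_{j-1}(E)\otimes S_j\to H^p_j(E)\ \text{ is onto whenever }\ H^{p+1}_{j-m+1}(E)=0.
\end{equation}

Put $\chi_j(E)=\sum_p(-1)^p\dim H^p_j(E)$, and let $\epsilon_j=\chi_{j+1}-\chi_j$ and $\mu_j=\chi_j-\chi_{j-m}$. The same spectral sequence gives
\begin{equation}\label{eq: recursion}
\mu_j=d_j(\chi_{j-1}-\chi_{j-m+1}).
\end{equation}
For $m=4$, this says that $\epsilon_{j+2}-\epsilon_j$ is independent of $j$. For $m=3$, it says that $\mu_j=d_j\epsilon_{j-2}$, whence $\mu_j=\mu_{j-1}/d_{j-1}+\mu_j/d_j+\mu_{j+1}/d_{j+1}$. Since $\sum_k1/d_k=1$ in that case, $(\mu_{j+1}-\mu_j)/(d_jd_{j+1})$ is independent of $j$. We define
\begin{equation}\label{eq: rank}
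\rk E=\begin{cases}\ell(\mu_{j+1}-\mu_j)/(d_jd_{j+1})=\ell(\epsilon_{j-1}/d_j-\epsilon_{j-2}/d_{j+1})&(m=3),\\ \epsilon_{j+2}-\epsilon_j&(m=4),\end{cases}
\end{equation}
and $\deg E=\mu_m/d_m=\epsilon_1+\dots+\epsilon_{m-2}$. Both are additive and integer-valued. In all cases
\begin{equation}\label{eq: second difference}
\mu_{j+m}-\mu_j=\ell\delta\rk E,
\end{equation}
so $\rk E\ge0$. If $\rk E=0$, then $\mu_j$ is a constant $\mu(E)\ge0$.

We call $E$ \emph{zero-dimensional} if $\rk E=0$ and $\mu(E)=0$. It is \emph{pure} if it has no non-zero zero-dimensional subsheaf, and \emph{torsion-free} if it has no non-zero subsheaf of rank zero.

Define the twist $N(D)$ by $N(D)_j=N_{j+m}$, so that $\cP_i(-D)=\cP_{i+m}$. The element $z$ gives a natural map $E(-D)\to E$, whose cokernel we denote by $E|_D$. A sheaf killed by $z$ is said to be \emph{on $D$}. Such a sheaf is a quotient of a sum of sheaves $\cP_i|_D$, so it has rank zero. It admits no non-zero map to any $\cP_i$, so its spaces $H^2_j$ vanish.

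The restriction of $E$ to $X\setminus D$ is the $\cH$-module $M(E)=\varinjlim(N_j,a)$. If $z$ is injective on $E$, we may regard the $N_j$ as a filtration of $M(E)$. Every finitely generated $\cH$-module arises in this way. For two such sheaves, any homomorphism $M(E)\to M(E')$ comes from a map $E\to E'(kD)$ with $k\gg0$. In particular, $\rk E$ depends only on $M(E)$. We use this to define rank and torsion-freeness for $\cH$-modules.

\begin{lemma}\label{lem: pure}
Suppose $H^0_j(E)=0$ for $j\ll0$. Then $E$ is pure. If moreover $z$ is injective on $E$ and $E|_D$ is pure, then $E$ is torsion-free. In particular, $\cP_i|_D$ is pure and $\cP_i$ is torsion-free.
\end{lemma}

\begin{proof}
Let $G\ne0$ be zero-dimensional, so that $\chi_j(G)$ is periodic. If $G$ is on $D$, then $H^2_j(G)=0$, and so $H^0_j(G)\ne0$ for some arbitrarily negative $j$. If $G$ has no non-zero subsheaf on $D$, then $z$ is bijective on $G$, and the same conclusion holds. This proves the first claim.

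For the second, let $G\subseteq E$ be the largest subsheaf of rank zero. Then $z$ is injective on $E/G$, so $G|_D\subseteq E|_D$. As $\chi_j(G|_D)=\mu(G)$ is constant, purity gives $G|_D=0$. Hence $G$ is zero-dimensional, and so $G=0$.
\end{proof}

The sheaves $\cL_j=\cP_j/\cP_{j+1}$ are on $D$, and they are pure by Lemma \ref{lem: pure}. There is a long exact sequence
\begin{equation}\label{eq: LES}
\cdots\to\Ext^p(\cL_j,E)\to H^p_j(E)\xrightarrow{\ a\ }H^p_{j+1}(E)\to\cdots.
\end{equation}
Suppose $z$ is injective on $E$, and let $G$ be on $D$. Then $\Hom(G,E)=0$, and $z$ induces zero on $\Ext^1(G,-)$. Therefore $\Ext^1(G(D),E)\cong\Hom(G,E|_D)$, and \eqref{eq: LES} gives
\begin{equation}\label{eq: epsilon}
\epsilon_j(E)=\dim\Hom(\cL_{j+m},E|_D)-\dim\Ext^2(\cL_j,E).
\end{equation}

\begin{remark}
For $K=\C$ and $m=3$, the summands of $\cP$ form an exceptional collection with three blocks, of sizes $d_1,d_2,d_3$. Such collections on commutative del Pezzo surfaces were found by Karpov and Nogin \cite{KaN}. For non-commutative surfaces defined by $\Z$-algebras of this shape, see \cite{OU}.
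\end{remark}

\section{Matrix Data and Boundary Conditions}\label{sec: data}

\subsection{ADHM Data}

\begin{definition}\label{def: datum}
A \emph{datum} is a pair $(V,W)$, where $V$ is a finite-dimensional $\cH^\circ$-module and $W$ is an $\tS_m$-submodule with $Vf_m\subseteq W\subseteq V$. It is \emph{cyclic} if $W\cH^\circ=V$. A morphism of data is an $\cH^\circ$-linear map $V\to V'$ sending $W$ into $W'$.
\end{definition}

By Proposition \ref{prop: Koszul}, $R_{ij}=S_i\otimes\dots\otimes S_j$ for $0\le j-i\le m-2$, and the first relation occurs at $j-i=m-1$. A $\cB$-module therefore consists of $S_k$-modules $N_k$, for $1\le k\le m$, and $K$-linear maps $a:N_k\to N_{k+1}$ such that
\[
xa^{m-1}=xU_1aU_2\cdots aU_m\qquad(x\in N_1).
\]
Suppose the first $m-2$ maps are bijective. We may then identify $N_1,\dots,N_{m-1}$ with a single $\cH^\circ$-module $V$, and the relation says that $V\to N_m$ commutes with $U_m$. This proves the following.

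\begin{lemma}\label{lem: data}
The assignment $(V,W)\mapsto(V,\dots,V,V/W)$ identifies data with those $\cB$-modules in which $a:N_k\to N_{k+1}$ is bijective for $k\le m-2$ and surjective for $k=m-1$.
\end{lemma}

We will also use a consequence of the identity $a^{m-1}U_j^{-1}=b_ja$. In any graded module,
\begin{equation}\label{eq: stable image}
\text{if $N_{j-m+1}a^{m-2}=N_{j-1}$, then $N_{j-1}a$ is an $S_j$-submodule of $N_j$.}
\end{equation}

\subsection{Flat Sheaves at Infinity}

The formula for $\phi'$ in \eqref{eq: resolution} makes sense for any $\tS_i$-module.

\begin{definition}
For a finite-dimensional $\tS_m$-module $W$, let $\cF(W)$ be the sheaf on $D$ represented by
\[
F(W)=\coker\big(\phi':W\otimes P_{2m-1}\to W\otimes(P_{m+1}/P_{2m+1})\big).
\]
\end{definition}

Thus $F(W)$ is generated by a copy of $W$ in degree $m+1$, with the relations $z=0$ and $xa^{m-2}=(xU_m)b_{2m}$ for $x\in W$. Put $p_i(j)=\chi_j(\cP_i)/|\Theta|$, which equals $|I_{ij}|$ for $j>i-m$.

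\begin{lemma}\label{lem: flat}
\begin{enumerate}
\item The functor $\cF$ is exact, and $\chi_j(\cF(W))=(p_{m+1}(j)-p_{2m-1}(j))\dim W$. In particular, $\chi_m(\cF(W))=0$.
\item The space $H^0_j(\cF(W))$ vanishes for $j<m$, and equals $F(W)_j$ for $m<j<2m$. In particular, $\cF(W)$ is pure.
\item We have $\Hom(\cL_{m+k},\cF(W))=0$ for $1\le k\le m-2$.
\item The functor $\cF$ is fully faithful.
\end{enumerate}
\end{lemma}

\begin{proof}
(i), (ii) If $f_m$ kills $W$, then \eqref{eq: resolution} gives $\cF(W)=W\otimes_{S_m}\cP_m|_D$. If $f_m$ is invertible on $W$, then $\Tor_*^{\tS_m}(W,Y)=0$ for every left $S_m$-module $Y$, so $\phi'$ is bijective on $W\otimes Y$. Taking $Y=\cH$ and $Y=P_{2m}$, we obtain an exact sequence
\begin{equation}\label{eq: F resolution}
0\to W\otimes P_{2m-1}\xrightarrow{\ \phi'\ }W\otimes P_{m+1}\to F(W)\to0.
\end{equation}
In these two cases, which include every simple $W$, the formula in (i) holds and gives $\dim F(W)_j$ for $j>2m$. Part (ii) then follows from Proposition \ref{prop: standard}(ii).

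For general $W$ and $j>2m$, the formula is an upper bound for $\dim F(W)_j$, because $F$ is right exact. It is a lower bound by semicontinuity, because rescaling $U_m$ by a general scalar makes $f_m$ invertible on $W$. Hence $\cF$ is exact. The functors $F(-)_j$ with $j<2m$ are also exact, as $\phi'$ is injective in these degrees. Both statements follow by induction on the length of $W$.

(iii) The space $F(W)_{m+k}$ is $W\otimes S_1\otimes\dots\otimes S_k$ for $k\le m-2$. For $k=m-1$, it is the quotient of this tensor product by the elements
\begin{equation}\label{eq: relation}
\sum_{c=0}^{d_{m-1}-1}\big(y_c\otimes1\otimes\dots\otimes1\otimes U_{m-1}^c-y_cU_m\otimes U_1\otimes\dots\otimes U_{m-2}\otimes U_{m-1}^{c+1}\big),\qquad y_c\in W.
\end{equation}
By (ii), we must show that $a$ is injective on $F(W)_{m+k}$. Only $k=m-2$ needs checking. Suppose \eqref{eq: relation} has last tensor factor $1$. The coefficient of $1\in S_1$ gives $y_c=0$ for $c\ne0$, and the coefficient of $U_1$ then gives $y_0=0$.

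(iv) By (ii), a map $\cF(W')\to\cF(W)$ is a $K$-linear map $\gamma:W'\to W\otimes S_1$ such that
\[
\gamma(x)\otimes1\otimes\dots\otimes1-\gamma(xU_m)U_1\otimes U_2\otimes\dots\otimes U_{m-1}
\]
has the form \eqref{eq: relation} for every $x$. We claim that $\gamma$ takes values in $W\otimes1$. For $m=4$, compare the coefficients of $1\in S_2$. For $m=3$, one of $d_1,d_2$ is at least three. If $d_1\ge3$, then $\gamma(W')$ and $\gamma(W')U_1$ both lie in $W\otimes1+W\otimes U_1$, which gives the claim. If $d_2\ge3$, the same reasoning in the last factor gives $y_c=0$ for $c\ne0$, and then $\gamma(x)=y_0\otimes1$.

Comparing the coefficients of $1$ and $U_1$ in $S_1$, the condition now reads $\gamma(xU_m)=\gamma(x)U_m$.
\end{proof}

\begin{definition}\label{def: instanton}
An \emph{instanton} is a sheaf $E$ on $X$ such that $z$ is injective on $E$, the restriction $E|_D$ is isomorphic to $\cF(W)$ for some $W$, and $H^0_m(E)=0$. It is \emph{locally free} if $M(E)$ is projective. It is \emph{stable} if $E\ne0$ and $\deg E'<0$ for every subsheaf $E'$ with $0<\rk E'<\rk E$.
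\end{definition}

An instanton has degree zero, since $\mu_m(E)=\chi_m(E|_D)=0$. As $a$ is injective on $H^0_\bullet(E)$, we have $H^0_j(E)=0$ for all $j\le m$. So instantons are torsion-free, by Lemma \ref{lem: pure}.

\section{The Correspondence}\label{sec: correspondence}

\subsection{From Matrices to Sheaves}

For a $\cB$-module $N$, consider the complex of projective graded modules
\begin{equation}\label{eq: monad}
C^{-1}=N_1\otimes P_m\ \xrightarrow{\ \partial\ }\ C^0=\bigoplus_{k=1}^{m-1}N_k\otimes P_{k+1}\ \xrightarrow{\ \partial\ }\ C^1=\bigoplus_{k=1}^mN_k\otimes_{S_k}P_k.
\end{equation}
We write $(x\otimes h)_k$ and $[x\otimes h]_k$ for elements of the $k$th summands of $C^0$ and $C^1$. The differentials are
\begin{align*}
\partial(x\otimes h)&=\sum_{k=1}^{m-1}\big(xa^{k-1}\otimes h-xU_1aU_2\cdots aU_k\otimes U_{k+1}\cdots U_mh\big)_k,\\
\partial(x\otimes h)_k&=[x\otimes h]_k-[xa\otimes h]_{k+1}.
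\end{align*}
Both sums in $\partial^2$ telescope, and they cancel by the relation in $\cB$.

In graded degrees $1\le j\le m$, the complex $C$ is a projective resolution of $N$. Indeed, $C$ is an exact functor of $N$, so we may assume that $N$ lies in one degree; then $C$ agrees with \eqref{eq: resolution} in this range. The associated complex of sheaves $\cC(N)$ therefore satisfies
\begin{equation}\label{eq: Beilinson}
\RHom(\cP,\cC(N))\cong N[-1].
\end{equation}

\begin{proposition}\label{prop: monad}
Let $N$ correspond to a datum $(V,W)$.
\begin{enumerate}
\item The complex $\cC(N)$ has no cohomology in degree $-1$.
\item It has no cohomology in degree $1$ if and only if $(V,W)$ is cyclic.
\item If $(V,W)$ is cyclic, the middle cohomology $E(V,W)$ is an instanton, and there is a natural isomorphism $E(V,W)|_D\cong\cF(W)$.
\item This instanton is locally free if and only if no non-zero submodule of $V$ is killed by $f_m$.
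\end{enumerate}
\end{proposition}

\begin{proof}
We regard the graded pieces $C_j$ as an increasing filtration of the complex of $\cH$-modules $M(C)$.

(i) An element of $V\otimes\cH$ killed by $\partial$ is fixed by $x\otimes h\mapsto xg\otimes g^{-1}h$ for each $g=U_1\cdots U_k$, and hence for all $g\in\Gamma$. Its second tensor factors then span a finite-dimensional left ideal of $\cH$. This ideal is zero, by the left-hand version of Lemma \ref{lem: pure}.

(ii) Extend $N$ to a graded module by putting $N_j=H^1(C_j)$ for all $j$. It is generated in degrees at most $m$. By \eqref{eq: stable image} and induction,
\begin{equation}\label{eq: surjective}
a:N_j\to N_{j+1}\ \text{ is onto for all }j\ge1.
\end{equation}
So the $N_j$ stabilise to $H^1(M(C))$. This is the quotient of $V\otimes_{\cH^\circ}\cH$ by the image of $W\otimes\cH$, which is $V/W\cH^\circ$.

(iii) The complex $\overline C_j=C_j/C_{j-m}$ represents the cone of $z$. For $j>m$ we have $H^1(\overline C_j)=0$, by \eqref{eq: surjective}. Its middle cohomology is
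\[
\overline M_j=Z_j/(C^0_{j-m}+\partial C_j^{-1}),\qquad Z_j=\{c\in C^0_j:\partial c\in C^1_{j-m}\}.
\]
We shall construct a map $F(W)\to\overline M$, prove that it is onto in degrees above $m$, and compare dimensions.

For $x\in W$, put $\xi(x)=\sum_k(x\otimes1)_k\in C^0_m$. Then $\partial\xi(x)=[x\otimes1]_1$, so $\xi(x)\in Z_{m+1}$. We have
\[
\partial(xU_m\otimes U_m^{-1})=\xi(xU_m)U_m^{-1}-\sum_{k=1}^{m-1}(xU_mU_1\cdots U_k\otimes U_{k+1}\cdots U_{m-1})_k.
\]
Modulo $C^0_{m-1}$, both the last sum and $\xi(x)$ equal $(x\otimes1)_{m-1}$. Hence $\xi(x)=\xi(xU_m)U_m^{-1}$ in $\overline M_{2m-1}$. This is the defining relation of $F(W)$, so $\xi$ extends to a map $F(W)\to\overline M$.

Next, let $j=k+m$ with $k\ge1$, and let $c\in Z_j$. The complexes $\sK_j(C^p)$ are exact. So $c$ lifts to some $\hat c\in C^0_{j-1}\otimes S_j$, and
\[
\partial\hat c=\partial c\otimes1+\phi(y)\qquad\text{for some }y\in C^1_{k+1}\otimes S_j.
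\]
By \eqref{eq: surjective}, $y=y_1+\partial y_0$ with $y_1\in C^1_k\otimes S_j$ and $y_0\in C^0_{k+1}\otimes S_j$. Replace $\hat c$ by $\hat c-\phi(y_0)$. Since $C^1_k$ is stable under $S_j=S_k$, we now have $\partial\hat c\in C^1_k\otimes S_j$. In other words,
\[
c=\sum_\alpha c_\alpha U_j^\alpha\qquad\text{with }c_\alpha\in C^0_{j-1}\text{ and }\partial c_\alpha\in C^1_k.
\]
If $k\ge2$, then \eqref{eq: surjective} gives $c_\alpha\in Z_{j-1}+C^0_k$, so $\overline M_j$ is generated by $\overline M_{j-1}$. If $k=1$, then $\partial c_\alpha=[x\otimes1]_1$, where $x$ has zero image in $H^1(C_m)=V/W$. So $x\in W$, and $c_\alpha-\xi(x)$ is a cycle in $C_m$, hence a boundary. This proves that $F(W)_j\to\overline M_j$ is onto for $j>m$.

Finally, let $j\gg0$ and write $p_i=p_i(j)$. By \eqref{eq: resolution}, the $k$th summand of $\overline C{}^1_j$ has dimension $(p_{k+1}-p_{k+m-1})\dim N_k$. Hence
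\begin{align*}
\dim\overline M_j-\dim H^{-1}(\overline C_j)&=\sum_{k=2}^{m-1}(p_k-p_{k+m})\dim V-\sum_{k=1}^m(p_{k+1}-p_{k+m-1})\dim N_k\\
&=(p_{m+1}-p_{2m-1})\dim W=\dim F(W)_j.
\end{align*}
It follows that $F(W)_j\cong\overline M_j$ and $H^{-1}(\overline C_j)=0$. So $z$ is injective on $E(V,W)$, with cokernel $\cF(W)$. The vanishing of $H^0_m$ follows from \eqref{eq: Beilinson}.

(iv) The terms of $M(C)$ are projective and its second differential is onto. So $M(E(V,W))$ is projective if and only if the first differential splits, that is, if and only if its $\cH$-dual is onto. The cokernel of that dual is $\cH\otimes_{\cH^\circ}V^*$. This is the vector space dual to the largest submodule of $V$ killed by $f_m$.
\end{proof}

\subsection{From Sheaves to Matrices}

\begin{proposition}\label{prop: converse}
Suppose $z$ is injective on $E$ and $H^0_m(E)=0$. The following are equivalent:
\begin{enumerate}
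\item $E$ is an instanton;
\item $\deg E=0$, and $\Hom(\cL_{m+k},E|_D)=0$ for $1\le k\le m-2$;
\item $E\cong E(V,W)$ for a cyclic datum $(V,W)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma \ref{lem: flat} shows that (i) implies (ii), and Proposition \ref{prop: monad} that (iii) implies (i).

Assume (ii). By \eqref{eq: epsilon}, the numbers $\epsilon_1,\dots,\epsilon_{m-2}$ are non-positive. Their sum is $\deg E=0$. Hence all the groups $\Ext^p(\cL_k,E)$ vanish for $1\le k\le m-2$, and by \eqref{eq: LES} the maps $a:H^p_k(E)\to H^p_{k+1}(E)$ are bijective for these $k$.

Let $N^p=\Ext^p(\cP,E)$. We have $N^0=0$. By \eqref{eq: onto}, \eqref{eq: stable image} and Lemma \ref{lem: data}, the module $N^2$ is a datum. The truncation map $\RHom(\cP,E)\to N^2[-2]$ corresponds to a map $E\to\cC(N^2)[-1]$. By Proposition \ref{prop: monad}(i), the target has cohomology only in positive degrees. The map is therefore zero, and $N^2=0$.

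The same argument now shows that $N^1$ is a datum. By \eqref{eq: Beilinson}, $E\cong\cC(N^1)$. As $E$ is a sheaf, this datum is cyclic.
\end{proof}

\begin{proposition}\label{prop: stable}
The instanton $E=E(V,W)$ is stable and locally free if and only if $V$ is simple and $W=Vf_m$.
\end{proposition}

\begin{proof}
By \eqref{eq: Beilinson}, $\epsilon_1=\dots=\epsilon_{m-2}=0$ and $\epsilon_{m-1}=\dim W$. So \eqref{eq: rank} gives
\begin{equation}\label{eq: rank W}
\rk E(V,W)=(\ell/d_m)\dim W.
\end{equation}

Let $V$ be simple and $W=Vf_m$. Cyclicity gives $W\ne0$, so $E$ is locally free by Proposition \ref{prop: monad}(iv). Let $E'\ne0$ be a subsheaf with $\deg E'\ge0$. Enlarging $E'$ without changing its rank does not decrease its degree, so we may assume that $E/E'$ is torsion-free. Then $E'|_D\subseteq\cF(W)$. By Lemma \ref{lem: flat}(iii) and \eqref{eq: epsilon}, $\deg E'\le0$. Proposition \ref{prop: converse} now gives $E'=E(V',W')$. The resulting map $V'\to V$ is non-zero, hence onto, and so $W'\to W$ is onto. Thus $\rk E'=\rk E$, and $E$ is stable.

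Conversely, let $E$ be stable and locally free. Choose a simple submodule $V'\subseteq V$. Then $W'=V'f_m\ne0$, so $(V',W')$ is cyclic. The map $E(V',W')\to E$ restricts on $D$ to the injection $\cF(W')\to\cF(W)$. Since $z$ is injective on its image, its kernel $G$ satisfies $G|_D=0$. So $G$ has rank zero and vanishes. Stability and \eqref{eq: rank W} give $W'=W$, and then $V'=V$ by cyclicity.
\end{proof}

\subsection{Moduli Spaces}\label{subsec: moduli}

Let $\Bbbk$ be a finitely generated commutative algebra. Consider the derived category of graded modules over $R\otimes_\C\Bbbk$, modulo torsion, and in it the thick subcategory generated by the $\cP_i\otimes_\C\Bbbk$. A \emph{family of instantons} over $\Bbbk$ is an object of this subcategory whose derived fibres at all closed points are instantons. For a commutative surface, this is the usual notion of a flat family. A \emph{family of cyclic data} is defined as in Definition \ref{def: datum}, with $V$ and $V/W$ finitely generated and projective over $\Bbbk$.

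\begin{proof}[Proof of Theorem \ref{thm: main}]
We allow any $K$. The functor $E$ is fully faithful by \eqref{eq: Beilinson}, Lemma \ref{lem: data} and Proposition \ref{prop: standard}(iv). It is essentially surjective by Proposition \ref{prop: converse}. The restriction to $D$, the rank and stability are given by Propositions \ref{prop: monad} and \ref{prop: stable} and by \eqref{eq: rank W}.

By \eqref{eq: resolution}, the object $\cP\otimes_\C\Bbbk$ generates the thick subcategory above. Its derived endomorphism algebra is $\cB\otimes_\C\Bbbk$. So this subcategory is equivalent to that of perfect complexes over $\cB\otimes_\C\Bbbk$, compatibly with base change. A perfect complex whose fibres lie in degree one is $N[-1]$ for a module $N$ that is projective over $\Bbbk$. Conversely, such a module is perfect by \eqref{eq: monad}. The conditions of Lemma \ref{lem: data} and cyclicity can be tested on fibres. Hence families of instantons are the same as families of cyclic data.
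\end{proof}

In particular, the moduli space of stable locally free instantons exists. It is the variety of simple $\cH^\circ$-modules not killed by $f_m$, stratified by the isomorphism type of the $S_m$-module $V/Vf_m$.

Now choose a conjugacy class $C_v\subseteq\GL_n(\C)$ for each vertex $v$ of $\Sigma$. Assume that $f_v(C_v)=0$ whenever $v$ does not have colour $m$, and that $f_v(C_v)\ne0$ for some $v$. Let $\mathfrak M(\mathbf C)$ be the character variety of irreducible local systems with these local monodromies. Its points are $\cH^\circ$-modules $V$ whose restrictions to each $\tS_k$ are all isomorphic. So they determine one $\tS_m$-module $W\cong Vf_m$, and by \eqref{eq: Beilinson} one class $\alpha=[E(V,Vf_m)]\in K_0(X)$.

\begin{theorem}\label{thm: moduli}
The character variety $\mathfrak M(\mathbf C)$ is isomorphic to the reduced moduli space of stable locally free instantons $E$ with $[E]=\alpha$ and $E|_D\cong\cF(W)$.
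\end{theorem}

\begin{proof}
Both are reduced subvarieties of the variety of simple $\cH^\circ$-modules, so it suffices to compare their points. Let $E(V,Vf_m)$ satisfy the stated conditions. The class $\alpha$ determines $V$ as an $S_k$-module for $k<m$, and it determines $V/Vf_m$ as an $S_m$-module. By Lemma \ref{lem: flat}(iv), $Vf_m\cong W$.

These data determine $V$ as an $\tS_m$-module. Indeed, consider the Jordan blocks of $y_v$. Those whose eigenvalue is not a root of $f_v$ are the same on $V$ and on $Vf_m$. The others become shorter by one, and their number for each eigenvalue is recorded by $V/Vf_m$. Hence $V\in\mathfrak M(\mathbf C)$.
\end{proof}

\begin{corollary}\label{cor: all}
Every $\GL_n$-character variety of irreducible local systems on a punctured sphere or torus, with arbitrary conjugacy classes at the punctures, is a moduli space of stable locally free instantons as in Theorem \ref{thm: moduli}.
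\end{corollary}

\begin{proof}
In type $\widetilde D_4$ we have $\Delta=\{\pm1\}\ltimes\Lambda$. Take $\Delta'=\{\pm1\}\ltimes r\Lambda$ for the sphere and $\Delta'=r\Lambda$ for the torus. For large $r$, all the punctures can be placed at vertices of colour $m$. At the remaining vertices, take $C_v=\{1\}$ and choose $f_v$ with $f_v(1)=0$. At the punctures, choose $f_v$ with $f_v(C_v)\ne0$.
\end{proof}

\section{Application to Ideals and Calogero--Moser Spaces}\label{sec: ideals}

From now on $K=\C$, so that $\cH$ is the GDAHA \eqref{eq: GDAHA}. The definitions of $\cH$ and $R$ are invariant under cyclic relabelling of the colours. Any colour $c$ can therefore take the role of $m$, and we speak of \emph{data of colour $c$}. We write $M(V,W)=M(E(V,W))$. This module is given explicitly by \eqref{eq: monad}, with $\cH$ in place of each $P_k$.

\begin{theorem}\label{thm: rank one}
Every finitely generated torsion-free $\cH$-module of rank one is isomorphic to exactly one of the following, where $c$ runs through the colours with $d_c=\ell$:
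\begin{enumerate}
\item $e\cH$, for a primitive idempotent $e\in S_c$;
\item $M(V,W)$, for a cyclic datum of colour $c$ with $\dim W=1$, taken up to isomorphism.
\end{enumerate}
The module $M(V,W)$ is projective if and only if no non-zero submodule of $V$ is killed by $f_c$.
\end{theorem}

To prove this, we show that each such module has a unique normalised extension to $X$, and that this extension is flat along $D$. We first need some information about the components of $D$.

\subsection{Sheaves on the Boundary}

\begin{lemma}\label{lem: free}
Let $N$ be a finitely generated graded module killed by $z$. Then $N_j$ is a free $S_j$-module for $j\gg0$.
\end{lemma}

\begin{proof}
For $j\gg0$ the complex $\sK_j(N)$ is exact. Let $\lambda$ be a root of $f_j$, with idempotent $e_\lambda\in S_j$. Up to a scalar in the first map, the $\lambda$-eigenspace of $\sK_j(N)$ is
\[
0\to N_{j-m}e_\lambda\xrightarrow{\ a\ }N_{j-m+1}\xrightarrow{\ \phi_\lambda\ }N_{j-1}\xrightarrow{\ ae_\lambda\ }N_je_\lambda\to0,\qquad\phi_\lambda=a^{m-2}-\lambda b_j.
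\]
For arbitrary $\lambda\in\C$, define $\phi_\lambda$ by the same formula, and put
\[
\psi_\lambda=a\,U_j\frac{f_j(U_j)-f_j(\lambda)}{U_j-\lambda}\,a:\ N_{j-m-1}\to N_{j-m+1},
\]
where the fraction is read as a polynomial. Then $\psi_\lambda\phi_\lambda=-f_j(\lambda)z=0$. So the ranks of $\psi_\lambda$ and $\phi_\lambda$ add up to at most $\dim N_{j-m+1}$.

If $\lambda$ is a root, the image of $\psi_\lambda$ is $N_{j-m}e_\lambda a$, and equality holds. Both ranks are lower semicontinuous in $\lambda$, so both take their generic values at every root. Hence $\dim N_{j-m}e_\lambda$ is the same for all roots $\lambda$.
\end{proof}

For a sheaf $G$ killed by a power of $z$, define
\[
\mult G=\mu(G)/(\ell\delta)\quad(m=3),\qquad\mult G=\tfrac12\big(\epsilon_0(G),\epsilon_1(G)\big)\quad(m=4).
\]
This is additive and invariant under twisting by $D$. If $E$ is torsion-free of rank one, then $\mult E|_D$ is $1$ or $(1,1)$, by \eqref{eq: rank} and \eqref{eq: second difference}.

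\begin{lemma}\label{lem: mult}
The components of $\mult G$ are non-negative integers. They all vanish if and only if $G$ is zero-dimensional.
\end{lemma}

\begin{proof}
We may assume that $G$ is on $D$. After twisting, we may also assume that, for $j\ge0$, the $S_j$-module $H^0_j(G)$ is free and the higher cohomology vanishes.

For $m=3$, label the colours so that $d_3=\ell$. Then $\mu(G)=d_2(\chi_1-\chi_0)$, and $d_1$ divides both $\chi_0$ and $\chi_1$. As $d_1d_2=\ell\delta$, this proves the lemma.

For $m=4$, all $\chi_j$ are even, so the components are integers. Suppose $G$ is simple and zero-dimensional. Then $(\chi_1,\dots,\chi_4)=(n,n',n,n')$ for some even $n,n'$. The resolution \eqref{eq: monad} gives
\[
\sum_p(-1)^p\dim\Ext^p(G,G)=(n^2+n'^2)-3nn'+nn'=(n-n')^2.
\]
The left-hand side is at most $2$, by Proposition \ref{prop: standard}(iii). So $n=n'$. Zero-dimensional sheaves have finite length, so they all have multiplicity $(0,0)$.

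Next, $\epsilon_i(\cL_i)=0$ and $\epsilon_{i+1}(\cL_i)=2$, so $\mult\cL_i$ is $(0,1)$ or $(1,0)$. The sum of the two components is always $\mu/4\ge0$. As $\cL_i$ is pure, its proper quotients are therefore zero-dimensional. Every sheaf on $D$ has a finite filtration by quotients of the $\cL_i$, since each $\cP_i|_D$ does. The lemma follows.
\end{proof}

\subsection{Normalised Extensions}

Every torsion-free sheaf $E$ of rank one embeds in some $\cP_i$. Indeed, as $j\to-\infty$, the dimension of $H^0_j(E)$ stays bounded while $\chi_j(E)\to+\infty$. So some $H^2_j(E)$ is non-zero, which gives a non-zero map $E\to\cP_{j+m}$. Its kernel has rank zero and therefore vanishes. In particular, $H^0_j(E)=0$ for $j\ll0$.

\begin{definition}
Let $d_j=\ell$. A torsion-free sheaf $E$ of rank one is \emph{normalised at $j$} if $E|_D$ is pure and $\epsilon_k(E)=0$ for $j-m<k<j-1$.
\end{definition}

Twisting by $D$ changes $j$ by $m$.

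\begin{proposition}\label{prop: extension}
Every torsion-free $\cH$-module of rank one equals $M(E)$ for a normalised sheaf $E$. This sheaf is unique up to isomorphism and twisting by $D$.
\end{proposition}

\begin{proof}
\emph{Existence.} By the remark above, the module embeds in $\cH=M(\cP_i)$. The induced filtration gives a sheaf $E$ with $E|_D\subseteq\cP_i|_D$, so $E|_D$ is pure.

Let $m=3$. For $d_j=\ell$, the number $\mu_j(E)=\ell\epsilon_{j-2}(E)$ is a multiple of $\ell$. By \eqref{eq: rank}, it increases by exactly $\ell$ from one such $j$ to the next. So it vanishes for exactly one such $j$, and $E$ is normalised there.

Let $m=4$. Since $\epsilon_{k+2}=\epsilon_k+1$, the function $\epsilon_k(E)$ has one even zero and one odd zero. We must make them adjacent. For $i\gg0$ of either parity, \eqref{eq: epsilon} gives a non-zero map $\cL_i\to E|_D$, which is injective by purity. Let $G\subset E|_D$ be the largest subsheaf containing $\cL_i$ with $G/\cL_i$ zero-dimensional, and let $E'\subset E$ be its preimage. Then $E'|_D$ is an extension of $G$ by $(E|_D/G)(-D)$, so it is pure.

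Replacing $E$ by $E'(D)$ leaves $\epsilon_k$ unchanged for $k\equiv i\pmod2$ and raises it by two for the other $k$. So either zero can be lowered by four without moving the other. Their difference is odd, so we can make it $\pm1$.

\emph{Uniqueness.} Let $E$ and $E'$ be normalised, with $M(E)\cong M(E')$. After twisting $E'$, we get an injection $E\to E'$ which does not factor through $E'(-D)$. Its cokernel $Q$ is killed by a power of $z$. The kernel of $z$ on $Q$ is a twist of $Q_0=\ker(E|_D\to E'|_D)$.

The image of $E|_D$ in $E'|_D$ is non-zero and pure. By Lemma \ref{lem: mult}, some component of $\mult Q_0$ vanishes. As $Q$ is filtered by subsheaves of twists of $Q_0$, the same component of $\mult Q$ vanishes. For $m=4$, a sheaf normalised at $j$ has
\begin{equation}\label{eq: floor}
\epsilon_k=\lfloor(k-j+3)/2\rfloor.
\end{equation}
So the even numbers $\epsilon_0(Q)$ and $\epsilon_1(Q)$ differ by at most one, and are equal. In all cases, then, $Q$ is zero-dimensional. Since $E|_D$ is pure, $Q_0=0$, and hence $Q=0$.
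\end{proof}

\begin{proposition}\label{prop: normalised}
A sheaf $E$ normalised at $m$ is either an instanton or isomorphic to $e\cP_m$ for a primitive idempotent $e\in S_m$.
\end{proposition}

\begin{proof}
We first show that $\Hom(\cL_{m+k},E|_D)=0$ for $1\le k\le m-2$.

Let $m=3$. By Lemma \ref{lem: flat}(i) and \eqref{eq: rank}, the sheaves $\cL_4$, $e\cP_3|_D$ and $E|_D$ have the same numbers $\chi_j$. They are pure of multiplicity one, so a non-zero map $\cL_4\to E|_D$ is an isomorphism. Suppose there is one. We have $H^0_j(\cL_4)=0$ for $j\le3$ and $H^1_j(\cL_4)=0$ for $j\ge3$. Hence, for $0\le j\le3$, the only cohomology of $E$ is $N_j=H^1_j(E)$, and $z:N_0\to N_3$ is bijective.

Since $\epsilon_1(E)=0$ and $\epsilon_2(E)=1$, the subspaces $N_0a\subset N_1$ and $N_0a^2\subset N_2$ are hyperplanes. Both $a$ and $b_3=U_1aU_2$ map the first isomorphically onto the second. The kernel of $a:N_1\to N_2$ is $\Hom(\cL_4,E|_D)\ne0$, so neither $a$ nor $b_3$ is invertible. Both therefore induce zero on the quotient lines, and $a-\lambda b_3$ is singular for every $\lambda$.

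Take $\lambda\ne0$ with $f_3(\lambda)\ne0$, and let $\C_\lambda$ be the corresponding $\tS_3$-module. By \eqref{eq: F resolution}, the kernel of $a-\lambda b_3$ is
\[
\Ext^1(\cF(\C_\lambda)(D),E)=\Hom(\cF(\C_\lambda),\cL_4)=\{s\in S_1:s\otimes1-\lambda sU_1\otimes U_2\in1\otimes S_2\}.
\]
For such an $s$, both $s$ and $sU_1$ are scalars, so $s=0$. This is a contradiction.

Let $m=4$, and suppose that $\cL_i$ maps non-trivially to $E|_D$, where $i=k+4$. This map is injective. By \eqref{eq: epsilon}, for $n\gg0$ we have
\[
2n=\epsilon_{k+4n}(E)=\dim\Hom(\cL_{i+4n},E|_D)\ge\dim\Hom(\cL_{i+4n},\cL_i).
\]
By Lemma \ref{lem: basis} and the cyclic symmetry of $\Delta$, the last number is the cardinality of $(I_{0,4n}\cap I_{1,4n+1})\setminus I_{1,4n}$. Place the vertices $\Delta_0,\dots,\Delta_3$ at $(0,0),(1,0),(1,1),(0,1)$. A path then takes unit steps of either sign, alternately horizontal and vertical. The translations by $(-2n,2c)$ with $|c|\le n$ all belong to this set. There are $2n+1$ of them, which is again a contradiction.

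If $H^0_m(E)=0$, Proposition \ref{prop: converse} now shows that $E$ is an instanton. Otherwise there is an injection $e\cP_m\to E$. Its cokernel $G$ has rank and degree zero, so it is zero-dimensional. For $j\ll0$ we have $H^0_j(E)=H^1_j(\cP_m)=0$, and so $H^0_j(G)=0$. By Lemma \ref{lem: pure}, $G=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: rank one}]
For $d_c=\ell$, the sheaves $e\cP_c$ and the instantons of colour $c$ with $\dim W=1$ are normalised at $c$. By Proposition \ref{prop: normalised} and Theorem \ref{thm: main}, they are pairwise non-isomorphic and exhaust the sheaves normalised at $c$. Now apply Proposition \ref{prop: extension}. The last assertion is Proposition \ref{prop: monad}(iv).
\end{proof}

\subsection{Calogero--Moser Spaces}\label{subsec: CM}

Let $d_m=\ell$. Fix a root $u$ of $f_m$, with idempotent $e\in S_m$, so that $e\cH e$ is the spherical subalgebra. With $\mathbf q$ as in \eqref{eq: q}, we assume that
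\begin{equation}\label{eq: generic}
\text{$\cH$ has no non-zero finite-dimensional modules, and $f_m(u\mathbf q^{-n})\ne0$ for $n\ge1$.}
\end{equation}
Taking determinants shows that this holds if the roots are multiplicatively independent.

\begin{definition}[{cf.\ \cite{EGO,CR}}]
The \emph{Calogero--Moser space} $\cM_n$ is the $\GL_{n\ell}$-character variety of solutions to $A_1\cdots A_m=1$ with the following semi-simple conjugacy classes. For $k<m$, every root of $f_k$ is an eigenvalue of $A_k$ of multiplicity $n\ell/d_k$. The eigenvalues of $A_m$ are $u\mathbf q^{-n}$ with multiplicity one, $u$ with multiplicity $n-1$, and the other roots of $f_m$ with multiplicity $n$. We let $\cM_0$ be a point.
\end{definition}

Let $[\mathrm{pt}]\in K_0(X)=K_0(\cB)$ be the class whose $k$th component is a free $S_k$-module of dimension $\ell$. We define $\Hilb^n(X\setminus D)$ as the moduli space of torsion-free sheaves $E$ of class $[e\cP_m]-n[\mathrm{pt}]$ with $E|_D$ pure. On a commutative del Pezzo surface, these are the ideal sheaves of subschemes of length $n$ that avoid $D$.

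\begin{theorem}\label{thm: CM}
Assume \eqref{eq: generic}. In each of the types $\widetilde D_4,\widetilde E_6,\widetilde E_7,\widetilde E_8$, the following hold.
\begin{enumerate}
\item We have $\Hilb^n(X\setminus D)\cong\cM_n$.
\item The functor $M\mapsto Me$ identifies the modules in Theorem \ref{thm: rank one} with the isomorphism classes of non-zero right ideals of $e\cH e$. All of them are projective.
\item The stably free ones correspond bijectively to the points of $\bigsqcup_{n\ge0}\cM_n$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) The sheaves in question are normalised at $m$. By Proposition \ref{prop: normalised}, the only one for $n=0$ is $e\cP_m$. For $n\ge1$, they are the instantons $E(V,W)$ such that $\dim V=n\ell$, the module $V$ is free over $S_k$ for $k<m$, and $V/W\oplus eS_m\cong S_m^n$.

For such a datum, or a family of them, taking determinants shows that $U_m$ acts on the line $W$ by $u\mathbf q^{-n}$. This is not a root of $f_m$, so $W=Vf_m$ and $V=W\oplus\ker f_m$. Thus $V\in\cM_n$. Conversely, $f_m$ has rank one on any $V\in\cM_n$. By \eqref{eq: generic} it kills no composition factor, so $V$ is simple and $(V,Vf_m)$ is cyclic. Now apply Theorem \ref{thm: main}.

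(ii) Choose a filtration $M_j$ on the module $M=\cH/\cH e\cH$, as in \S\ref{subsec: sheaves}. For large $j$ divisible by $m$, the $S_m$-module $M_j/M_{j-m}$ is killed by $e$, and it is free by Lemma \ref{lem: free}. So it vanishes, and $M$ is finite-dimensional. By \eqref{eq: generic}, $\cH=\cH e\cH$.

Hence $M\mapsto Me$ is a Morita equivalence, under which right ideals of $e\cH e$ correspond to submodules of $e\cH$. The non-zero ones are torsion-free of rank one. Conversely, a torsion-free module of rank one embeds in $\cH$, hence in a sum of copies of $e\cH$, and hence in $e\cH$. Projectivity follows from Theorem \ref{thm: rank one} and \eqref{eq: generic}.

(iii) Such an ideal $Me$ is stably free if and only if $[M]=[e\cH]$ in $K_0(\cH)$. For a point of $\cM_n$, the complex \eqref{eq: monad} gives
\[
[M]=n\ell\Big(m-2-\sum_k1/d_k\Big)[\cH]+[e\cH]=[e\cH].
\]

Conversely, let $E$ be normalised at $j$, with $M(E)$ stably isomorphic to $e\cH$. Then $[E]-[e\cP_m]$ is an integer combination of classes of sheaves on $D$. We claim that $m$ divides $j$. For $m=4$, this follows from \eqref{eq: floor}, since every $\epsilon_k(E)-\epsilon_k(e\cP_4)$ is even. For $m=3$, Lemma \ref{lem: mult} shows that $\ell\delta$ divides $\mu_j(e\cP_3)$. This number vanishes at $j=3$ and increases by $\ell$ from one index with $d_j=\ell$ to the next. There are exactly $\delta$ such indices in each period, which proves the claim. After twisting, we may take $j=m$.

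For a sheaf $G$ on $D$, the class $\sum_p(-1)^p[H^p_k(G)]\in K_0(S_k)$ is a multiple of $[S_k]$. For $k\gg0$ this is Lemma \ref{lem: free}, and the complexes $\sK_k$ extend it to all $k$. So each component of $[E]-[e\cP_m]$ in $K_0(\cB)$ is a multiple of the regular module. Since $E$ is normalised at $m$ and has rank one, these components all have the same dimension. Hence $[E]=[e\cP_m]-n[\mathrm{pt}]$ for an integer $n$, which is non-negative by Proposition \ref{prop: normalised}. Now apply (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: ideals intro}]
Let the roots of $f_1,f_2,f_3,f_4$ be
\[
\{k_0,-k_0^{-1}\},\qquad\{u_0,-u_0^{-1}\},\qquad\{u_1,-u_1^{-1}\},\qquad\{k_1t^{-2},-k_1^{-1}\},
\]
and take $u=k_1t^{-2}$. Then $\mathbf q=t^{-2}$ and $u\mathbf q^{-n}=k_1t^{2n-2}$. So $\cM_n$ is the variety of \cite{CR}, where $k_1,u_1$ are called $k_n,u_n$.

The elements $T_0=U_1$, $T_0^\vee=U_2$, $T_1^\vee=U_3$ and $T_1=tU_4$ satisfy the quadratic relations with parameters $k_0,u_0,u_1,k_1t^{-1}$. They also satisfy $q^{1/2}T_0T_0^\vee T_1^\vee T_1=1$ with $q^{1/2}=t^{-1}$. This identifies $\cH$ with the stated DAHA. The determinant of the last relation on a finite-dimensional module contradicts multiplicative independence, unless the module is zero. The second condition in \eqref{eq: generic} is immediate, so Theorem \ref{thm: CM} applies.
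\end{proof}

\section{The Classical Level}\label{sec: classical}

We keep $K=\C$, $d_m=\ell$ and the idempotent $e\in S_m$. In place of \eqref{eq: generic}, we now assume that
\begin{equation}\label{eq: classical}
\text{$e\cH e$ is commutative, and $\cH=\cH e\cH$.}
\end{equation}
By \cite{EOR}, this holds if $\mathbf q=1$ and the roots are otherwise generic: $\cH$ is then an Azumaya algebra of degree $\ell$, and $e$ has rank one in each fibre. We prove Theorem \ref{thm: classical intro} under the assumption \eqref{eq: classical} alone.

\begin{proposition}\label{prop: del Pezzo}
The category $\coh X$ is that of coherent sheaves on a smooth del Pezzo surface of degree $\delta$, with $e\cP_m=\cO_X$. The element $z$ defines an anticanonical curve $D$. The function $\rk$ is the usual rank, and $\deg E=c_1(E)\cdot D$.
\end{proposition}

\begin{proof}
The graded algebra $A=\bigoplus_{n\ge0}eR_{m,m+mn}e$ is commutative. It is a domain, because $e\cH$ is torsion-free of rank one. The functor $N\mapsto\bigoplus_nN_{m+mn}e$ is a quotient functor from graded $R$-modules to graded $A$-modules. It sends $eP_m$ to $A$, so $A$ is noetherian.

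Suppose the image of a finitely generated module $N$ is finite-dimensional. Then $M(N)e=0$, so $M(N)=0$ by \eqref{eq: classical}, and $N$ is killed by a power of $z$. By Lemma \ref{lem: free}, $N/Nz$ vanishes in all large degrees divisible by $m$, and hence in all large degrees. So $N$ is finite-dimensional. It follows that $\coh X$ is the category of finitely generated graded $A$-modules modulo finite-dimensional ones.

Put $\chi(E)=\sum_p(-1)^p\dim H^p_m(E)e$. The $e$-components of the complexes $\sK_j$, together with \eqref{eq: second difference}, give
\begin{equation}\label{eq: RR}
\chi(E(nD))-\chi(E((n-1)D))=\deg E+n\delta\rk E.
\end{equation}
So every Hilbert function over $A$ is eventually polynomial. Hence $\C^*$ acts freely on the complement of the vertex in $\Spec A$. Thus $\coh X$ is the category of coherent sheaves on the integral surface $\Proj A$, and $z$ is a section of an ample line bundle. The surface is smooth because $\Ext^p$ vanishes for $p>2$.

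By \eqref{eq: RR}, $\chi(\cO_X(nD))=1+\delta n(n+1)/2$. Riemann--Roch gives $D^2=\delta$ and $(K_X+D)\cdot D=0$. Since $\chi(\cO_X(-D))=1$, the class $K_X+D$ is effective, and so it is zero. Comparing \eqref{eq: RR} with Riemann--Roch identifies the rank and degree.
\end{proof}

\begin{lemma}\label{lem: curve}
The curve $D$ is a nodal rational curve for $m=3$, and a union of two smooth conics for $m=4$. If $\nu:\widetilde D\to X$ is its normalisation, then $\bigoplus_{k=1}^{m-2}\cL_{m+k}\cong\nu_*\cO_{\widetilde D}(-1)$.
\end{lemma}

\begin{proof}
Let $m=3$. By Lemma \ref{lem: mult}, every sheaf on $D$ has degree divisible by $\delta=D^2$. So $D$ is an integral curve of arithmetic genus one, and its compactified Jacobian is isomorphic to $D$.

The cokernels of $a-\lambda b_6:\cP_5\to\cP_4$ form a flat family of torsion-free sheaves of rank one on $D$, parametrised by $\mathbb P^1$ minus the roots of $f_3$. For $\lambda\in\C^*$ they are the sheaves $\cF(\C_\lambda)$, which are pairwise non-isomorphic by Lemma \ref{lem: flat}(iv). For $\lambda=0$ and $\lambda=\infty$ both are isomorphic to $\cL_4$, because $b_6=U_1aU_2$. We obtain a birational morphism from $\mathbb P^1$ to the compactified Jacobian which identifies two points. Hence $D$ is nodal, and $\cL_4$ is the singular point of the compactified Jacobian. As $\chi(\cL_4)=0$, it equals $\nu_*\cO(-1)$.

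Let $m=4$. The sheaves $\cL_5$ and $\cL_6$ are pure of degree two, and their proper quotients are zero-dimensional. So each is torsion-free of rank one on an integral curve of degree two, that is, on a smooth conic. The two conics are distinct because $\mult\cL_5\ne\mult\cL_6$. Since $D^2=4$, their union is $D$. Finally, $\chi(\cL_5)=\chi(\cL_6)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: classical intro}]
Let $E$ be torsion-free. By \eqref{eq: epsilon}, condition (ii) of Proposition \ref{prop: converse} says that $\Ext^*(\cL_k,E)=0$ for $1\le k\le m-2$. By Serre duality and Lemma \ref{lem: curve}, this is equivalent to $\RHom(L\nu^*E,\cO(-1))=0$. That holds if and only if the cohomology sheaves of $L\nu^*E$ are trivial bundles. Equivalently, $E$ is locally free along $D$ and $\nu^*E$ is trivial.

The locally free instantons are therefore the vector bundles with $\nu^*E$ trivial and $\Hom(\cP_m,E)=0$. The sheaf $\cP_m$ is a sum of $\ell$ non-isomorphic line bundles of degree zero. A stable bundle of degree zero that receives a non-zero map from one of them is isomorphic to it. The result now follows from Theorem \ref{thm: main}.
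\end{proof}

\begin{remark}
The curve $D$ defines a Poisson structure on the moduli space of stable bundles on $X$ \cite{Bot}. Its symplectic leaves are obtained by fixing the restriction to $D$ \cite{Rai13}. By Theorem \ref{thm: moduli}, the leaves on which this restriction becomes trivial on $\widetilde D$ are character varieties of the sphere with three or four punctures.
\end{remark}

\begin{thebibliography}{DNVdB04}

\bibitem[ADHM78]{ADHM} M. Atiyah, V. Drinfeld, N. Hitchin, and Yu. Manin. Construction of instantons. \emph{Phys. Lett. A}, \textbf{65}:185--187, 1978.

\bibitem[AZ94]{AZ} M. Artin and J. J. Zhang. Noncommutative projective schemes. \emph{Adv. Math.}, \textbf{109}:228--287, 1994.

\bibitem[BCE08]{BCE} Yu. Berest, O. Chalykh, and F. Eshmatov. Recollement of deformed preprojective algebras and the Calogero--Moser correspondence. \emph{Mosc. Math. J.}, \textbf{8}:21--37, 2008.

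\bibitem[BGK02]{BGK} V. Baranovsky, V. Ginzburg, and A. Kuznetsov. Quiver varieties and a noncommutative $\mathbb P^2$. \emph{Compos. Math.}, \textbf{134}:283--318, 2002.

\bibitem[Boc12]{Boc} R. Bocklandt. Consistency conditions for dimer models. \emph{Glasg. Math. J.}, \textbf{54}:429--447, 2012. arXiv:1104.1592.

\bibitem[Bot95]{Bot} F. Bottacin. Poisson structures on moduli spaces of sheaves over Poisson surfaces. \emph{Invent. Math.}, \textbf{121}:421--436, 1995.

\bibitem[BRT13]{BRT} Yu. Berest, A. Ramadoss, and X. Tang. The Picard group of a noncommutative algebraic torus. \emph{J. Noncommut. Geom.}, \textbf{7}:335--356, 2013.

\bibitem[BW00]{BW00} Yu. Berest and G. Wilson. Automorphisms and ideals of the Weyl algebra. \emph{Math. Ann.}, \textbf{318}:127--147, 2000.

\bibitem[BW02]{BW02} Yu. Berest and G. Wilson. Ideal classes of the Weyl algebra and noncommutative projective geometry (with an appendix by M. Van den Bergh). \emph{IMRN}, \textbf{2002}(26):1347--1396, 2002.

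\bibitem[CBS06]{CBS} W. Crawley-Boevey and P. Shaw. Multiplicative preprojective algebras, middle convolution and the Deligne--Simpson problem. \emph{Adv. Math.}, \textbf{201}:180--208, 2006.

\bibitem[CR24]{CR} O. Chalykh and B. Ryan. DAHAs of type $C^\vee C_n$ and character varieties, 2024. arXiv:2410.23456.

\bibitem[Dav11]{Dav} B. Davison. Consistency conditions for brane tilings. \emph{J. Algebra}, \textbf{338}:1--23, 2011.

\bibitem[DNVdB04]{DNVdB} K. De Naeghel and M. Van den Bergh. Ideal classes of three-dimensional Sklyanin algebras. \emph{J. Algebra}, \textbf{276}:515--551, 2004.

\bibitem[Don84]{Don} S. Donaldson. Instantons and geometric invariant theory. \emph{Commun. Math. Phys.}, \textbf{93}:453--460, 1984.

\bibitem[EG02]{EG} P. Etingof and V. Ginzburg. Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism. \emph{Invent. Math.}, \textbf{147}:243--348, 2002.

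\bibitem[EGO06]{EGO} P. Etingof, W. L. Gan, and A. Oblomkov. Generalized double affine Hecke algebras of higher rank. \emph{J. Reine Angew. Math.}, \textbf{600}:177--201, 2006.

\bibitem[EOR07]{EOR} P. Etingof, A. Oblomkov, and E. Rains. Generalized double affine Hecke algebras of rank $1$ and quantized del Pezzo surfaces. \emph{Adv. Math.}, \textbf{212}:749--796, 2007.

\bibitem[ER05]{ER} P. Etingof and E. Rains. New deformations of group algebras of Coxeter groups. \emph{IMRN}, \textbf{2005}(10):635--646, 2005.

\bibitem[FLTZ11]{FLTZ} B. Fang, C.-C. M. Liu, D. Treumann, and E. Zaslow. A categorification of Morelli's theorem. \emph{Invent. Math.}, \textbf{186}:79--114, 2011.

\bibitem[Gro14]{Gro} M. Groechenig. Hilbert schemes as moduli of Higgs bundles and local systems. \emph{IMRN}, \textbf{2014}(23):6523--6575, 2014.

\bibitem[Jar99]{Jar} M. Jardim. Nahm transform for doubly-periodic instantons, 1999. arXiv:math/9910120.

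\bibitem[KKO01]{KKO} A. Kapustin, A. Kuznetsov, and D. Orlov. Noncommutative instantons and twistor transform. \emph{Commun. Math. Phys.}, \textbf{221}:385--432, 2001.

\bibitem[KN90]{KrN} P. Kronheimer and H. Nakajima. Yang--Mills instantons on ALE gravitational instantons. \emph{Math. Ann.}, \textbf{288}:263--307, 1990.

\bibitem[KN98]{KaN} B. Karpov and D. Nogin. Three-block exceptional collections over del Pezzo surfaces. \emph{Izv. Math.}, \textbf{62}:429--463, 1998.

\bibitem[Kuw20]{Kuw} T. Kuwagaki. The nonequivariant coherent-constructible correspondence for toric stacks. \emph{Duke Math. J.}, \textbf{169}:2125--2197, 2020.

\bibitem[LB95]{LB} L. Le Bruyn. Moduli spaces for right ideals of the Weyl algebra. \emph{J. Algebra}, \textbf{172}:32--48, 1995.

\bibitem[MM11]{MM} H. Minamoto and I. Mori. The structure of AS-Gorenstein algebras. \emph{Adv. Math.}, \textbf{226}:4061--4095, 2011.

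\bibitem[Moc14]{Moc} T. Mochizuki. Asymptotic behaviour and the Nahm transform of doubly periodic instantons with square integrable curvature. \emph{Geom. Topol.}, \textbf{18}:2823--2949, 2014.

\bibitem[NS07]{NS} T. Nevins and J. T. Stafford. Sklyanin algebras and Hilbert schemes of points. \emph{Adv. Math.}, \textbf{210}:405--478, 2007.

\bibitem[Obl04]{Ob} A. Oblomkov. Double affine Hecke algebras and Calogero--Moser spaces. \emph{Represent. Theory}, \textbf{8}:243--266, 2004.

\bibitem[OU25]{OU} S. Okawa and K. Ueda. Marked Artin--Schelter surfaces of del Pezzo types, 2025. arXiv:2508.04986.

\bibitem[Rai13]{Rai13} E. Rains. Birational morphisms and Poisson moduli spaces, 2013. arXiv:1307.4032.

\bibitem[Rai19]{Rai19} E. Rains. The birational geometry of noncommutative surfaces, 2019. arXiv:1907.11301.

\end{thebibliography}
\end{document}
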